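\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
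\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[Purely wild covers over a fixed finite field]{A Riemann existence theorem for purely wild covers over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an amalgam generated by $r$ copies of the additive group $\F_q$, where each pair of copies satisfies the relations that hold in a given linear algebraic group. For $q$ beyond an explicit bound, we show that the whole profinite completion of $\Gamma$ is the Galois group of a regular extension of $\F_q(z)$. The $r$ branch points can be prescribed, the inertia groups are the images of the $r$ copies of $\F_q$, and the local extensions are explicit. Every finite quotient of $\Gamma$ also satisfies Abhyankar's arithmetic conjecture for the affine line over $\F_q$. The results apply to $2$-spherical Kac--Moody--Steinberg groups, among them hyperbolic groups with property (T). The proof rests on a form of patching that needs no complete or large base field. As an application, we obtain explicit hyperbolic groups with finite central extensions that are not residually finite.
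\end{abstract}

\maketitle

\section{Introduction}
This article shows how to patch purely wild covers without enlarging the finite field over which they are defined. The outcome is a class of infinite finitely presented groups whose finite quotients are all realized over one finite field, with the same branch points and the same local equations.

Let $p$ be a prime. A finite group is a \textit{quasi $p$-group} if it is generated by its $p$-subgroups. Over an algebraically closed field of characteristic $p$, these are exactly the Galois groups of connected \'etale covers of the affine line. This was conjectured by Abhyankar \cite{Abh57} and proved by Raynaud \cite{Ray94}, and Harbater \cite{Ha94} treated all affine curves. Abhyankar's Inertia Conjecture \cite[Section~16]{Abh01} predicts the inertia groups of such covers. Das extended its purely wild case to several branch points, as the Generalized Purely Wild Inertia Conjecture.

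\begin{conj}[The GPWIC, {\cite[Conjecture~6.8]{Das20}}]\label{conj_GPWIC}
Let $Q_1, \ldots, Q_r$ be non-trivial $p$-subgroups of a finite group $G$ whose conjugates generate $G$. Let $a_1, \ldots, a_r$ be distinct points of $\PP^1$ over an algebraically closed field of characteristic $p$. Then some connected $G$-Galois cover of $\PP^1$ has $Q_i$ as an inertia group above $a_i$ for each $i$ and is \'etale elsewhere.
\end{conj}

Abhyankar also expected that no constants are needed. For quasi $p$-groups his Affine Arithmetical Conjecture says the following.

\begin{conj}[\cite{Abh01}, see {\cite[Section~5]{HOPS}}]\label{conj_AAC}
For every power $q$ of $p$, every quasi $p$-group is the Galois group of a connected \'etale cover of $\A^1_{\F_q}$.
\end{conj}

The inertia conjectures have been verified for several families; see \cite{BP}, \cite{DK}, \cite{Das20} and \cite[Section~4]{HOPS}. Our starting point is \cite{Das21}, where Conjecture~\ref{conj_GPWIC} is proved for many products of alternating and symmetric groups by patching covers for smaller groups. The patching used there takes place over a field of Laurent series and is followed by a specialization. The specialization has to be chosen again for each group, and control of the field of constants is lost. For the same reason, the general realizations over $\F_q(z)$ in \cite{FV} and \cite{Pop} require $q$ to be large in terms of the group. Over a fixed finite field, the classical sources of infinite Galois towers with bounded ramification are class field theory and the linear groups coming from modular varieties; see \cite{Iha} and \cite{FKV}. What is missing is an analogue of Riemann's existence theorem, in which the inertia groups generate a group with an explicit presentation and \emph{every} finite quotient of that group gives a cover.

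We prove such a theorem. Take $r \geq 3$ copies $U_1, \ldots, U_r$ of the additive group $\F_q$. For each pair $i<j$, let $P_{ij}$ be a connected matrix group over $\F_q$ such that $P_{ij}(\F_q)$ is generated by images of $U_i$ and $U_j$, given by polynomials of degree at most $d$. Let $\Gamma$ be the amalgam of the finite groups $P_{ij}(\F_q)$ along the $U_i$ (Definition~\ref{def_amalgam}), and let $\wh\Gamma$ be its profinite completion. Nothing is assumed about triples of indices, and $\Gamma$ need not lie in an algebraic group.

\begin{theorem}[Theorem~\ref{thm_line}]\label{thm_intro_line}
Suppose that $q \geq (2dr)^r$, and let $a_0, a_1, \ldots, a_r$ be distinct points of $\PP^1(\F_q)$. There is a regular Galois extension of $\F_q(z)$ with group $\wh\Gamma$ that is unramified outside $a_1, \ldots, a_r$ and totally split at $a_0$. For $1 \leq i \leq r$, the image of $U_i$ is both a decomposition group and an inertia group above $a_i$.
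\end{theorem}

The local extension at $a_i$ is given by one explicit Artin--Schreier equation. Thus, for every finite quotient $G$ of $\Gamma$, with $Q_i$ the image of $U_i$, the conclusion of Conjecture~\ref{conj_GPWIC} holds over $\F_q$ itself, with conductors bounded independently of $G$. We deduce the theorem from a statement about affine space. Lang's isogeny of $P_{ij}$ gives a $P_{ij}(\F_q)$-Galois \'etale cover of the $(x_i,x_j)$-plane in $\A^r$.

\begin{theorem}[Theorem~\ref{thm_space}, Corollary~\ref{cor_A1}]\label{thm_intro_space}
Suppose that $q \geq (2dr)^r$. The monodromy homomorphisms of the Lang covers of the coordinate planes extend simultaneously to a surjection $\pi_1(\A^r_{\F_q}, 0) \to \wh\Gamma$. Every finite quotient of $\Gamma$ is the Galois group of a geometrically connected \'etale cover of $\A^1_{\F_q}$.
\end{theorem}

The use of Lang's isogeny to construct covers of the affine line is due to Nori \cite{Nori}. Theorem~\ref{thm_intro_space} extends it from algebraic groups to their amalgams, including the finite quotients that have no known algebraic origin. We do not prove Conjectures~\ref{conj_GPWIC} and~\ref{conj_AAC} for all groups. Remark~\ref{rmk_limits} shows that our theorems fail for free products, and that some lower bound on $q$ is necessary.

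A typical example, with $r=3$, $d=1$ and $q=p \geq 223$, is the Kac--Moody--Steinberg group
\begin{equation}\label{eq_KMS}
\begin{split}
\Gamma_p = \langle\, a,b,c \mid{} & a^p,\ b^p,\ c^p,\ [a,b,a],\ [a,b,b],\ [b,c,b],\ [b,c,c],\\
& [a,c,a],\ [a,c,c,a],\ [a,c,c,c] \,\rangle .
\end{split}
\end{equation}
It is infinite and hyperbolic, and it has property (T) \cite[Theorem~1.3]{CCKW}. It maps onto the alternating group of degree $(p^{3n}-p^3)/n$ for every prime $n \geq 3$ \cite[Corollary~1.4]{CK}. So the infinite product of these alternating groups is one quotient of a single Galois group over $\F_p(z)$ with three branch points and inertia groups of order $p$.

Because the field of constants stays finite, the theory of Frobenius weights can be applied to $\Gamma$.

\begin{theorem}[Theorem~\ref{thm_H2}, Corollary~\ref{cor_hyperbolic}]\label{thm_intro_H2}
Suppose that $q \geq (2dr)^r$. Let $\Gamma' \subset \Gamma$ have finite index, let $e \in H^2(\Gamma',\Z)$ have infinite order, and let $\ell \neq p$ be a prime. For all large $n$, the central extension of $\Gamma'$ by $\Z/\ell^n$ defined by $e$ is not residually finite. For $p \geq 223$, a subgroup of finite index in $\Gamma_p$ has such extensions, and they are hyperbolic groups that are not virtually torsion-free.
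\end{theorem}

A hyperbolic group that is not residually finite was first constructed by OpenAI \cite{OAI}; see also \cite{ST} and \cite{LM}. Our argument does not use those constructions. The phenomenon in Theorem~\ref{thm_intro_H2} is the one that Deligne \cite{Del78} found for arithmetic groups, but here no congruence subgroup theorem is used. We also show that $\Gamma$ has no infinite linear quotient in any odd characteristic other than $p$ (Corollary~\ref{cor_linear}).

The idea of the proof is to patch along the hyperplane at infinity of a projective space, instead of along the closed fibre of a curve over a complete ring. In dimension at least three, a Lefschetz theorem of Grothendieck and Mich\`ele Raynaud makes the patched cover algebraic over any base field. We choose monomial coordinates on $\A^r$ so that, on each chart at infinity, one variable is very small compared with the others. On that chart we use the cover already constructed in the remaining variables. The induction starts with two variables, where we must show that a small variable can be dropped from Lang's equation. This is the only place where $q$ has to be large. The condition resembles the criteria for property (T) in \cite{DJ} and \cite{EJ}, which also involve only pairs of generating subgroups.

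\section{Notation, Conventions and Definitions}\label{sec_notation}
The following notation is fixed for the rest of the article.

\begin{enumerate}
\item $q$ is a power of the prime $p$, and $\F = \F_q$. For a variety $V$ over $\F$, we write $\overline{V}$ for its base change to an algebraic closure.
\item $r \geq 3$ is an integer, and $I$, $J$ denote subsets of $\{1, \ldots, r\}$. We write $J-k$ for $J \setminus \{k\}$ and omit braces in subscripts.
\item $\A^J$ is the affine space over $\F$ with coordinates $x_i$, $i \in J$. Its function field is $K_J$, its completed local ring at the origin is $\cO_J$, and $T_J \subset \A^J$ is the complement of the coordinate hyperplanes. For $I \subset J$, a cover of $\A^I$ is regarded as a cover of $\A^J$ by pullback along the projection.
\item Covers are finite and need not be connected. Fundamental groups of affine spaces are based at a geometric point over the origin. The \textit{geometric} fundamental group of $V$ is $\pi_1(\overline V)$.
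\end{enumerate}

We use the Zariski--Nagata purity theorem freely. We also use that the completion of a normal $\F$-algebra of finite type along any ideal is normal, since such algebras are excellent.

\begin{definition}\label{def_amalgam}
An \textit{additive amalgam} of rank $r$ and degree at most $d$, where $d \geq 1$, consists of the following data over $\F$ for each pair $i<j$:
\begin{enumerate}
\item a smooth connected closed subgroup $P_{ij}$ of some $\mathrm{SL}_n$;
\item homomorphisms $u_i, u_j \colon \mathbb{G}_a \to P_{ij}$ whose matrix entries are polynomials of degree at most $d$, such that $u_i(\F)$ and $u_j(\F)$ generate $P_{ij}(\F)$.
\end{enumerate}
The dependence of $u_i$ on the pair is suppressed. The \textit{group of the amalgam} is the quotient $\Gamma$ of the free product of the $P_{ij}(\F)$ in which, for each $i$ and $a \in \F$, the elements $u_i(a)$ of the different factors are identified. We write $U_i$ for the additive group $\F$ with its homomorphism to $\Gamma$.
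\end{definition}

The group $\Gamma$ is finitely presented, and its finite quotients are quasi $p$-groups.

\begin{example}\label{ex_KMS}
Let $p \geq 5$. Take for $P_{ij}$ a maximal unipotent subgroup of a split group of type $A_1 \times A_1$, $A_2$, $B_2$ or $G_2$, and for $u_i$, $u_j$ the two simple root subgroups. This gives the $2$-spherical Kac--Moody--Steinberg groups; see \cite{EJ} and \cite{CCKW}. The smallest representations of the four groups give $d \leq 2$, and $d=1$ if $G_2$ does not occur. The group $\Gamma_p$ of \eqref{eq_KMS} has types $A_2$, $A_2$, $B_2$. The $P_{ij}$ need not be unipotent: one may take $\mathrm{SL}_2$ with two opposite root subgroups.
\end{example}

Let $F$ raise the entries of a matrix to the $q$-th power. Define the \textit{Lang covers} of the coordinate axes and planes by
\[
L_i \colon\ \alpha^q - \alpha = x_i, \qquad\qquad L_{ij} \colon\ F(h) = u_i(x_i)\,u_j(x_j)\,h, \quad h \in P_{ij} \quad (i<j).
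\]
These are \'etale torsors under $U_i$ and $P_{ij}(\F)$, the latter acting on the right. The points $\alpha=0$ and $h=1$ over the origin determine monodromy homomorphisms
\[
\lambda_i \colon \pi_1(\A^{\{i\}}) \longrightarrow U_i, \qquad \lambda_{ij} \colon \pi_1(\A^{\{i,j\}}) \longrightarrow P_{ij}(\F).
\]
Over the $x_i$-axis, $\alpha \mapsto u_i(\alpha)$ maps $L_i$ to $L_{ij}$. So $\lambda_{ij}$ restricts to $u_i\lambda_i$ on that axis, and likewise for $j$. Since $L_i$ is geometrically connected, $\lambda_i$ and $\lambda_{ij}$ are surjective on geometric fundamental groups.

\section{Purely wild covers for amalgams}\label{sec_main}
We begin with the algebraization theorem that takes the place of formal patching. It is due to Grothendieck \cite[Expos\'e~XII]{SGA2} for vector bundles. For more general sheaves see \cite{MRay} and the chapter \emph{Algebraic and Formal Geometry} of \cite{Stacks}. We include a proof of the case we need.

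\begin{lemma}\label{lem_Lef}
Let $\PP$ be a projective space of dimension $n \geq 3$ over a field, and let $\wh\PP$ be its formal completion along a hyperplane $t=0$.
\begin{enumerate}
\item If $\cG'$ and $\cG$ are coherent on $\PP$ and $\cG$ is reflexive, then $\Hom(\cG',\cG) = \Hom(\wh{\cG}',\wh\cG)$.
\item Every reflexive coherent sheaf $\cF$ on $\wh\PP$ is the completion of a reflexive coherent sheaf on $\PP$.
\end{enumerate}
\end{lemma}

\begin{proof}
A reflexive sheaf $\cG$ has depth at least $2$ at closed points. So $H^0(\cG(-j))$ and $H^1(\cG(-j))$ vanish for large $j$, and $H^0(\cG) = H^0(\wh\cG)$. Applying this to the reflexive sheaf $\sHom(\cG',\cG)$ gives (1).

For (2), put $\cF_j = \cF/t^j\cF$, which is a coherent sheaf on $\PP$. A reflexive module over a regular local ring of dimension $e$ has projective dimension at most $\max(0,e-2)$. Hence $\sExt^{n-1}(\cF,\cO)=0$, and $\cE = \sExt^{n-2}(\cF,\cO)$ has stalks of finite length at closed points. Fix $j$ with $t^{j-1}\cE=0$. The sheaves $\sExt^{n-1}(\cF_1,\cO)$ and $\sExt^{n-1}(\cF_j,\cO)$ are quotients of $\cE(1)$ and $\cE(j)$. The natural map from the first to the second is induced by $t^{j-1}$, so it is zero. By Serre duality and Serre vanishing, $H^1(\cF_j(e)) \to H^1(\cF_1(e))$ is zero for $e \ll 0$.

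Put $M_e = H^1(\wh\PP,\cF(e)) = \varprojlim_i H^1(\cF_i(e))$, and consider the exact sequence
\[
H^0(\cF(e)) \longrightarrow H^0(\cF_1(e)) \longrightarrow M_{e-1} \xrightarrow{\ t\ } M_e \longrightarrow H^1(\cF_1(e)).
\]
For $e \ll 0$ the last map is zero. Then $M_e = t^iM_{e-i}$ for all $i$, so $M_e$ maps to zero in every $H^1(\cF_i(e))$, and $M_e=0$. It follows that all the $M_e$ have finite dimension. For $e \gg 0$ the maps $M_{e-1} \to M_e$ are surjective, so they are eventually bijective. Then all sections of $\cF_1(e)$ lift, and by Nakayama's lemma $\cF$ is a quotient of a finite sum of sheaves $\cO(-e)$. The kernel is again reflexive. So $\cF$ is the cokernel of a map between two such sums, and this map is algebraic by (1). Thus $\cF$ is the completion of a coherent sheaf, and hence also of its double dual.
\end{proof}

\subsection{Patching at infinity}\label{sec_patching}
Fix an integer $m \geq 1$. For $k \in J$ define the monomials
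\begin{equation}\label{eq_t}
s_i = x_i^{\,m^{i-1}}, \qquad\qquad t_{J,k} = s_k^{\,r+1-|J|} \prod_{i \in J} s_i .
\end{equation}
For fixed $J$ the exponent matrix of the $t_{J,k}$ is nonsingular, so $K_J$ is finite over the field that they generate. Let $\PP_J$ be the projective space with affine coordinates $1/t_{J,k}$, $k \in J$. Let $X_J$ be its normalization in $K_J$, and let $Z_J \subset X_J$ be the preimage of the hyperplane at infinity.

For $\emptyset \neq I \subset J$, let $A_{J,I}$ be the integral closure in $K_J$ of
\[
\F\big[\, t_{J,k},\ t_{J,k}/t_{J,i} \ : \ k \in I,\ i \in J \,\big].
\]
The open subsets $\Spec A_{J,k}$ of $X_J$ lie over standard charts of $\PP_J$ and cover $Z_J$. Their intersection over $k \in I$ is $\Spec A_{J,I}$, and there $Z_J$ is defined by any $t_{J,k}$ with $k \in I$. The torus $T_J$ is a principal open subset of each $\Spec A_{J,I}$. Let $\wh A_{J,I}$ be the completion along $Z_J$, and put
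\[
R_{J,I} = \wh A_{J,I} \otimes_{A_{J,I}} \cO(T_J).
\]
There are natural maps $R_{J,I} \to R_{J,I'}$ for $I \subset I'$.

The ring $A_{J,I}$ contains $s_k/s_i$ for $k \in I$ and $i \in J$, because it contains a positive power of it. For distinct $j,k \in I$, the quotient $t_{J,j}/t_{J-k,j} = s_k/s_j$ is therefore a unit of $A_{J,I}$. So $A_{J-k,I-k} \subset A_{J,I}$, and this inclusion induces a map $R_{J-k,I-k} \to R_{J,I}$. All these maps are compatible with one another.

\begin{definition}\label{def_system}
A \textit{patching system of level $n$} consists of \'etale covers $Y_J \to \A^J$ for all $J$ with $|J| \leq n$, where $Y_\emptyset$ is a finite set $\Omega$ of $\F$-points, together with isomorphisms
\[
\varphi_{J,k} \colon Y_J \xrightarrow{\ \sim\ } Y_{J-k} \quad \text{over } R_{J,k} \qquad (k \in J).
\]
For distinct $j,k \in J$ we require
\begin{equation}\label{eq_square}
\varphi_{J-k,j} \circ \varphi_{J,k} = \varphi_{J-j,k} \circ \varphi_{J,j} \quad \text{over } R_{J,jk}.
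\end{equation}
A morphism of patching systems is a family of morphisms of covers that commutes with the $\varphi_{J,k}$.
\end{definition}

Removing the elements of a nonempty $I \subset J$ one at a time gives an isomorphism $\varphi_{J,I} \colon Y_J \to Y_{J \setminus I}$ over $R_{J,I}$. By \eqref{eq_square}, it does not depend on the order.

\begin{proposition}\label{prop_extend}
Every patching system of level $2$ extends, functorially, to a patching system of level $r$.
\end{proposition}

\begin{proof}
Suppose that the system is given up to level $n-1$, where $n \geq 3$, and let $|J|=n$. We drop $J$ from the notation for $X$, $Z$, $T$, $A$ and $R$.

\underline{Step 1:} We construct a sheaf of algebras along $Z$. For $k \in J$, let $B^0_k$ be the integral closure of $A_k$ in the coordinate ring of the pullback of $Y_{J-k}$ to $T$. Put $B_k = B_k^0 \otimes_{A_k} \wh A_k$. For $I \ni k$, the ring $B_k \otimes_{\wh A_k} \wh A_I$ is the completion of a localization of $B_k^0$. So it is normal and finite over $\wh A_I$. It is therefore the integral closure of $\wh A_I$ in the coordinate ring of $Y_{J-k}$ over $R_I$. Consequently the isomorphism
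\[
\varphi_{J-j,k}^{-1} \circ \varphi_{J-k,j} \colon Y_{J-k} \longrightarrow Y_{J-j} \quad \text{over } R_{jk}
\]
identifies $B_k$ with $B_j$ over $\wh A_{jk}$. On a triple overlap $I=\{i,j,k\}$, these isomorphisms commute with the isomorphisms $\varphi_{J-k,I-k}$, $\varphi_{J-j,I-j}$, $\varphi_{J-i,I-i}$ onto the single cover $Y_{J \setminus I}$. So they satisfy the cocycle condition, and the $B_k$ glue to a coherent sheaf of algebras on the completion of $X$ along $Z$.

\underline{Step 2:} We algebraize this sheaf. Regard it as a sheaf on the completion of $\PP_J$. It is reflexive, since each $B_k^0$ is normal, finite and torsion-free over a chart of $\PP_J$. By Lemma~\ref{lem_Lef}(2), it is the completion of a reflexive sheaf $\cB$. By Lemma~\ref{lem_Lef}(1), its multiplication and the structure map from $\cO_X$ are algebraic, and they satisfy the axioms of a commutative algebra. Thus $\cB$ is a finite $\cO_X$-algebra with $\cB \otimes \wh A_k = B_k$ for all $k$.

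\underline{Step 3:} We show that $\cB$ defines an \'etale cover of $\A^J$. Let $\xi \in T$ be a point of codimension at most one. Its closure in $X$ meets the ample divisor $Z$, say in a point of $\Spec A_k$. The map $\Spec \wh A_k \to \Spec A_k$ is flat and its image contains that point, so its image contains $\xi$. Since $\cB \otimes R_k$ is \'etale over $R_k$, faithfully flat descent shows that $\cB$ is \'etale at $\xi$.

Let $Y_J$ be the normalization of $\A^J$ in the generic fibre of $\cB$. Over $T$, the algebra $\cB$ satisfies Serre's condition $S_2$ and is \'etale in codimension one, so its spectrum agrees with $Y_J$. The equalities $\cB \otimes \wh A_k = B_k$ now give isomorphisms $\varphi_{J,k}$, and \eqref{eq_square} holds by the choice of gluing maps.

The $x_k$-adic valuation is nonnegative on $A_k$ and positive on $t_{J,k}$. So there is a map $R_k \to K_{J-k}((x_k))$. Over this field $Y_J$ is isomorphic to $Y_{J-k}$, and hence $Y_J$ is unramified along $x_k=0$. By purity, $Y_J$ is \'etale over $\A^J$. Every step is functorial, by Lemma~\ref{lem_Lef}(1).
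\end{proof}

The next lemma converts the isomorphisms at infinity into statements about the coordinate hyperplanes and the origin.

\begin{lemma}\label{lem_restrict}
In a patching system, the fibre of each $Y_J$ over the origin is naturally identified with $\Omega$. For $k \in J$, there is an isomorphism of covers $Y_J|_{x_k=0} \cong Y_{J-k}$ that respects these identifications.
\end{lemma}

\begin{proof}
Give $x_i$ the weight $m^{r-i}$, so that all the $s_i$ have the same positive weight. Let $\Lambda$ be the ring of formal series in the $x_i^{\pm 1}$, $i \in J$, with only finitely many terms below any given weight. It contains $\cO_J$. All terms of an element of $A_{J,I}$ have nonnegative weight, and $t_{J,k}$ has positive weight. So there are compatible maps $R_{J,I} \to \Lambda$.

Through the trivialization $\varphi_{J,J} \colon Y_J \to \Omega$, each $\omega \in \Omega$ gives a section $y_{J,\omega}$ of $Y_J$ over $\Lambda$. Over $\cO_J$, the cover $Y_J$ is a disjoint union of schemes $\Spec(\cO_J \otimes \F')$ with $\F'/\F$ finite. Since $\Lambda \otimes \F'$ is a domain, no proper extension $\F'$ embeds in $\Lambda$. Hence the $y_{J,\omega}$ are sections over $\cO_J$. Their values at the origin give the natural identification of the fibre with $\Omega$.

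Put $y = x_k \prod_{i \in J-k} x_i^{-m^r}$. The normal ring $\cO(\A^{J-k})[y]$ contains $A_{J,k}$, and $y$ divides $t_{J,k}$ in it. So $\wh A_{J,k}$ maps to $\cO(\A^{J-k})[[y]] \subset K_{J-k}[[x_k]]$. Thus $\varphi_{J,k}$ gives an isomorphism over $K_{J-k}((x_k))$. By normality it extends over $K_{J-k}[[x_k]]$, and its reduction modulo $x_k$ extends to an isomorphism $\theta \colon Y_J|_{x_k=0} \to Y_{J-k}$ over $\A^{J-k}$.

It remains to compare the sections. Let $\Lambda'$ be the ring of those series in $\Lambda$ that also lie in $\cO_{J-k}[[y]][x_i^{-1} : i \in J]$. It contains $\cO_J$ and the image of $R_{J,k}$, and it is a subring of both $\Lambda$ and $\Frac(\cO_{J-k})((x_k))$. By construction, $\varphi_{J,k}$ sends $y_{J,\omega}$ to $y_{J-k,\omega}$ over $\Lambda$. The same is therefore true over $\Lambda'$, and so over $\Frac(\cO_{J-k})((x_k))$. Reducing modulo $x_k$, we see that $\theta$ sends the restriction of $y_{J,\omega}$ to $y_{J-k,\omega}$.
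\end{proof}

\subsection{Lang's theorem for amalgams}\label{sec_Lang}
From now on, $\Gamma$ is the group of an additive amalgam of rank $r$ and degree at most $d$. We take
\[
m = 2dr \qquad\text{and assume that}\qquad q \geq m^r.
\]
For a finite $\Gamma$-set $\Omega$, put
\[
Y_\emptyset = \Omega, \qquad Y_i = (L_i \times \Omega)/U_i, \qquad Y_{ij} = (L_{ij} \times \Omega)/P_{ij}(\F).
\]

\begin{proposition}\label{prop_level2}
These covers form a patching system of level $2$, functorially in $\Omega$. The identification of Lemma~\ref{lem_restrict} sends $\omega$ to the class of $(1,\omega)$ in the fibre of $Y_{ij}$ over the origin.
\end{proposition}

\begin{proof}
The Lang map $w \mapsto F(w)w^{-1}$ of a smooth group $P$ is \'etale. Hensel's lemma therefore gives the following.
\begin{quote}
$(*)$ Let $D$ be a $t$-adically complete $\F$-algebra, and let $\mathfrak{n}$ be the radical of $tD$. If $c \in P(D)$ and $c \equiv 1 \bmod \mathfrak n$, then $F(w)=cw$ has a unique solution $w \in P(D)$ with $w \equiv 1 \bmod \mathfrak n$.
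\end{quote}

For $J=\{i\}$ we have $R_{J,i} = \F((x_i))$. The root $\alpha_0 = -\sum_{n \geq 0} x_i^{q^n}$ trivializes $L_i$ and defines $\varphi_{J,i}$.

Now let $J=\{i,j\}$, where either index may be the larger. Write $P$ and $L$ for the group and the Lang cover attached to this pair. To define $\varphi_{J,j}$, we construct a $U_i$-equivariant map $L_i \to L$ over $R_{J,j}$. Substitute $h = u_i(\alpha)w$, where $\alpha^q-\alpha=x_i$. The equation of $L$ becomes
\[
F(w) = c\,w, \qquad c = u_i(-\beta)\,u_j(x_j)\,u_i(\beta), \qquad
\beta = \begin{cases} \alpha & \text{if } i<j,\\ \alpha^q & \text{if } i>j.\end{cases}
\]
The entries of $c-1$ are linear combinations of monomials $x_j^e\beta^f$ with $e \geq 1$ and $0 \leq f \leq 2d$.

Let $D$ be the integral closure of $A_{J,j}$ in $K_J(\alpha)$, and put $t=t_{J,j}=s_j^rs_i$. We claim that these monomials lie in the radical of $tD$. Let $v$ be the valuation of a height one prime of $D$, and put $\mu = \max(0,-v(x_i))$. Since $s_j/s_i \in D$, we have $(r+1)v(s_j) \geq v(t) \geq 0$. Also $r\,v(s_j) = v(t)-v(s_i)$. Together these give
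\[
v(x_j) \geq \frac{m^{i-j}}{r}\,\mu, \qquad \text{with strict inequality if } v(t)>0.
\]
If $i<j$, then $v(\beta) \geq -\mu/q$ and $m^{i-j}/r \geq m^{1-r}/r = 2d/m^r \geq 2d/q$. If $i>j$, then $v(\beta) \geq -\mu$ and $m^{i-j}/r \geq 2d$. In both cases $v(x_j^e\beta^f) \geq 0$, with strict inequality if $v(t)>0$. This proves the claim, because $D$ is normal.

Apply $(*)$ to the $t$-adic completion $\wh D$. The ring $\wh D \otimes_{\wh A_{J,j}} R_{J,j}$ is the coordinate ring of $L_i$ over $R_{J,j}$. So $h = u_i(\alpha)w$ defines a map $L_i \to L$ over $R_{J,j}$. Replacing $\alpha$ by $\alpha+a$ with $a \in \F$ replaces $c$ by $u_i(a)^{-1}c\,u_i(a)$. By uniqueness it replaces $w$ by $u_i(a)^{-1}w\,u_i(a)$, and hence $h$ by $h\,u_i(a)$. The map is thus equivariant. It induces an isomorphism $Y_i \to Y_J$, and we let $\varphi_{J,j}$ be the inverse.

Finally we check \eqref{eq_square}. Setting $\alpha=\alpha_0$ gives a map $\wh D \to R_{J,J}$. Its image lies in $\wh A_{J,J}$, since that ring is normal. The resulting point $h \in P(\wh A_{J,J})$ solves the equation of $L$ and is congruent to $1$ modulo the radical of $t$. The same holds for the point obtained by exchanging $i$ and $j$. Both $x_i$ and $x_j$ lie in that radical, so the two points are equal by $(*)$. This is \eqref{eq_square}. In the ring $\Lambda$ of Lemma~\ref{lem_restrict}, the entries of $h-1$ have positive weight, which gives the last assertion.
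\end{proof}

By Proposition~\ref{prop_extend}, this system extends to level $r$. We denote its cover of $\A^r$ by $Y(\Omega)$.

\begin{theorem}\label{thm_space}
There is a continuous homomorphism $\rho \colon \pi_1(\A^r) \to \wh\Gamma$ whose restriction to each coordinate plane is the composite
\[
\pi_1(\A^{\{i,j\}}) \xrightarrow{\ \lambda_{ij}\ } P_{ij}(\F) \longrightarrow \wh\Gamma .
\]
It is surjective on the geometric fundamental group. The cover that it attaches to a finite $\Gamma$-set $\Omega$ is $Y(\Omega)$, and this cover is totally split over the origin.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_restrict}, the fibre of $Y(\Omega)$ over the origin is $\Omega$. So $\pi_1(\A^r)$ acts continuously on every finite $\Gamma$-set, compatibly with all maps of $\Gamma$-sets. The automorphism group of the forgetful functor on finite $\Gamma$-sets is $\wh\Gamma$, and this defines $\rho$. Applying Lemma~\ref{lem_restrict} repeatedly, we identify the restriction of $Y(\Omega)$ to the $(x_i,x_j)$-plane with $Y_{ij}$, compatibly with the fibres over the origin. By Proposition~\ref{prop_level2}, $\pi_1(\A^{\{i,j\}})$ therefore acts on $\Omega$ through $\lambda_{ij}$. The image of the geometric fundamental group is closed and contains the images of all the $P_{ij}(\F)$, so it is $\wh\Gamma$.
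\end{proof}

\subsection{Covers of the line}\label{sec_line}
We first obtain Conjecture~\ref{conj_AAC} for the quotients of $\Gamma$.

\begin{corollary}\label{cor_A1}
Every finite quotient $G$ of $\Gamma$ is the Galois group of a geometrically connected \'etale cover of $\A^1_{\F}$.
\end{corollary}

\begin{proof}
The cover $Y(G)$ is $G$-Galois and geometrically connected. By Chebotarev's theorem, there are closed points of $\A^r$, of pairwise distinct degrees greater than one, whose Frobenius classes exhaust the conjugacy classes of $G$. Choose closed points of $\A^1$ with the same residue fields. By the Chinese remainder theorem, some morphism $\A^1 \to \A^r$ sends them to the given points and sends $0$ to $0$. The monodromy group of the pullback of $Y(G)$ meets every conjugacy class, so it equals $G$. The pullback is connected and has a rational point, so it is geometrically connected.
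\end{proof}

The curve in this proof depends on $G$. We now give one curve that works for all $G$. Let $a_0, \ldots, a_r \in \PP^1(\F)$ be distinct, and choose the coordinate $z$ so that $a_0=\infty$. Choose $b \in \{3r-2,\,3r-1\}$ prime to $p$, and put
\[
f_i = (z-a_i)^{-b} \prod_{1 \leq j \leq r,\ j \neq i} (z-a_j)^3 \qquad (1 \leq i \leq r).
\]
All the $f_i$ vanish at $\infty$ to the same order $b-3(r-1)>0$. Let $C = \PP^1 \setminus \{a_1, \ldots, a_r\}$, and define $\gamma \colon C \to \A^r$ by $x_i = f_i^{\,m^{r-i}}$. Then $\gamma(a_0)=0$.

\begin{theorem}\label{thm_line}
The homomorphism $\rho \circ \gamma_* \colon \pi_1(C) \to \wh\Gamma$ is surjective on the geometric fundamental group. In the corresponding extension of $\F(z)$, the point $a_0$ splits completely. For $1 \leq i \leq r$, the equation
\begin{equation}\label{eq_local}
\alpha^q-\alpha = f_i^{\,m^{r-i}}
\end{equation}
defines a totally ramified $U_i$-extension of $\F((z-a_i))$. Up to conjugation, the local monodromy at $a_i$ is that of \eqref{eq_local} followed by $U_i \to \wh\Gamma$.
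\end{theorem}

\begin{proof}
The assertion about $a_0$ follows from Theorem~\ref{thm_space}. Let $J=\{1,\ldots,r\}$, and write $X=X_J$ and $t_k=t_{J,k}$.

\underline{Step 1:} We compute the local monodromy. Along $\gamma$ we have $s_i = f_i^M$, where $M=m^{r-1}$. At $a_i$, the functions $t_k$ with $k \neq i$ all have order $(3r-b)M>0$, while $t_i$ has negative order. So $\gamma$ induces a map $R_{J,J-i} \to \F((z-a_i))$. Over this field, $\varphi_{J,J-i}$ identifies $Y(\Omega)$ with $Y_i$, naturally in $\Omega$. This gives the description of the local monodromy.

Write $m^{r-i} = p^em'$ with $p \nmid m'$. The degree $p$ quotients of \eqref{eq_local} are the Artin--Schreier equations with right side $c f_i^{m'}$, $c \in \F^\times$. The pole order $bm'$ is prime to $p$, so all of them are ramified. Hence \eqref{eq_local} is totally ramified of degree $q$.

\underline{Step 2:} We reduce surjectivity to a connectedness statement. From here on we work over an algebraic closure of $\F$. Let $G$ be a finite quotient of $\Gamma$, and let $Q_i \subset G$ be the image of $U_i$. Let $Y^* \to X$ be the normalization of $X$ in the function field of $Y(G)$. The restriction of $\gamma$ to $C - a_0$ maps into $T_J$ and extends to a morphism $\PP^1 \to X$. Let $D \to \PP^1$ be the smooth completion of $\gamma^*Y(G)$. We claim that the finite $G$-equivariant map
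\[
D \longrightarrow Y^* \times_X \PP^1
\]
is bijective. The group $G$ acts transitively on the fibres of both sides over $\PP^1$. So it suffices to show that each fibre on the right has at least as many points as the fibre on the left. This is clear away from $a_0, \ldots, a_r$.

For $i \geq 1$, the fibre of $D$ over $a_i$ has $[G:Q_i]$ points, by Step~1. The point $a_i$ maps to a point of $Z_J \cap \Spec A_{J,J-i}$. Over $\wh A_{J,J-i}$, the algebra $\cB$ from the proof of Proposition~\ref{prop_extend} is the normalization in $Y_i$. So it is a product of $[G:Q_i]$ faithful finite algebras, one for each orbit of $U_i$ on $G$. Since $Y^*$ surjects onto $\Spec\cB$, its fibre has at least $[G:Q_i]$ points. In the same way $a_0$ maps to $Z_J \cap \Spec A_{J,J}$, where the fibre has $|G|$ points. This proves the claim. It remains to show that $Y^* \times_X \PP^1$ is connected.

\underline{Step 3:} Choose $N$ such that the $x_i$ are Laurent monomials in the $t_k^{1/N}$. The normalization $\PP'$ of $\PP_J$ in the field generated by the $t_k^{1/N}$ is again a projective space of dimension $r$, and it maps finitely onto $X$. Its function field is obtained from that of $X$ by a Galois extension of degree prime to $p$ and a purely inseparable extension. As $G$ is a quasi $p$-group, the normalized pullback $V \to \PP'$ of $Y^*$ is an irreducible $G$-Galois cover.

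Let $W \subset \PP' \times_X \PP^1$ be an irreducible curve that dominates $\PP^1$. The Fulton--Hansen theorem \cite{FH} says the following: if an irreducible projective variety maps to $\PP^r \times \PP^r$ with image of dimension greater than $r$, then the preimage of the diagonal is connected. Applied to $V \times W$, it shows that $V \times_{\PP'} W$ is connected. This scheme maps $G$-equivariantly to $Y^* \times_X \PP^1$ and surjects onto $\PP^1$. It therefore surjects onto $Y^* \times_X \PP^1$, which is thus connected.
\end{proof}

\section{Consequences for the amalgams}\label{sec_groups}
We keep the assumption $q \geq (2dr)^r$ and fix a prime $\ell \neq p$. The arithmetic input is the following standard consequence of Deligne's theorem.

\begin{lemma}\label{lem_weights}
Let $V$ be a smooth variety over $\F$, and let $i \geq 1$. The invariants and the coinvariants of Frobenius on $H^i(\overline V,\Z/\ell^n)$ have order bounded independently of $n$. So does $H^2(V,\Z/\ell^n)$.
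\end{lemma}

\begin{proof}
The $\Z_\ell$-modules $H^*(\overline V,\Z_\ell)$ are finitely generated. The Frobenius eigenvalues on $H^i(\overline V,\mathbb{Q}_\ell)$ have weight at least $i$ \cite[Corollaire~3.3.5]{Del80}, so none of them equals $1$. The first assertion follows from the universal coefficient sequence, and the second from the Hochschild--Serre spectral sequence.
\end{proof}

\begin{theorem}\label{thm_H2}
Let $\Gamma' \subset \Gamma$ have finite index. There is an integer $N \geq 1$ that annihilates the image of
\[
H^2(\wh{\Gamma'},\Z/\ell^n) \longrightarrow H^2(\Gamma',\Z/\ell^n)
\]
for every $n$. Let $e \in H^2(\Gamma',\Z)$ have infinite order, and let $E_n$ be the central extension of $\Gamma'$ by $\Z/\ell^n$ defined by $e$. For all large $n$, every subgroup of finite index in $E_n$ meets $\Z/\ell^n$ non-trivially. In particular, $E_n$ is neither residually finite nor virtually torsion-free.
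\end{theorem}

\begin{proof}
Let $M$ be the $\Gamma$-module of functions $\Gamma/\Gamma' \to \Z/\ell^n$. By Shapiro's lemma, it suffices to consider the map $H^2(\wh\Gamma,M) \to H^2(\Gamma,M)$. Let $c \in H^2(\wh\Gamma,M)$.

The group $H^2(\pi_1(\A^r),M)$ injects into $H^2(\A^r,M) = H^2(Y(\Gamma/\Gamma'),\Z/\ell^n)$. By Lemma~\ref{lem_weights}, it is killed by an integer $N_1$ independent of $n$. So $\rho$ lifts to a homomorphism $\rho_1$ from $\pi_1(\A^r)$ to the extension of $\wh\Gamma$ by $M$ with class $N_1c$.

By Theorem~\ref{thm_space}, $\rho$ is trivial on the image of $\ker\lambda_{ij} = \pi_1(L_{ij})$. Thus $\rho_1$ gives a homomorphism $\pi_1(L_{ij}) \to M$. Its restriction to the geometric fundamental group is a Frobenius invariant class in $H^1(\overline L_{ij},M)$. By Lemma~\ref{lem_weights}, these classes are killed by an integer $N_2$ independent of $n$, $c$, $i$ and $j$.

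Push out along multiplication by $N_2$ on $M$. We obtain a lift $\rho_2$ of $\rho$ to the extension $E$ with class $N_1N_2c$, and $\rho_2$ is trivial on each $\pi_1(\overline L_{ij})$. On the geometric fundamental group of each coordinate plane, $\rho_2$ therefore factors through a homomorphism $P_{ij}(\F) \to E$. These homomorphisms agree on each $U_i$, as one sees by restricting $\rho_2$ to the $x_i$-axis. So they define a homomorphism $\Gamma \to E$ that lifts $\Gamma \to \wh\Gamma$. Hence $N_1N_2c$ vanishes on $\Gamma$, and we may take $N=N_1N_2$.

Now suppose that $E_n$ has a subgroup of finite index that meets $\Z/\ell^n$ trivially. We may take this subgroup normal. Then $E_n$ is pulled back from a central extension of a finite quotient of $\Gamma'$. By the first part, $Ne \in \ell^nH^2(\Gamma',\Z)$. Since $\Gamma'$ is finitely presented, $H^2(\Gamma',\Z)$ is finitely generated. So this can happen for only finitely many $n$.
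\end{proof}

\begin{corollary}\label{cor_hyperbolic}
Let $p \geq 223$, and let $\Gamma_p$ be the group \eqref{eq_KMS}. Let $\Gamma'$ be the intersection of the kernels of the three retractions $\Gamma_p \to P_{ij}(\F_p)$, each of which kills one generator. For every prime $\ell \neq p$, some central extension of $\Gamma'$ by a cyclic $\ell$-group is a hyperbolic group that is neither residually finite nor virtually torsion-free.
\end{corollary}

\begin{proof}
Here $(2dr)^r = 216$. The retractions exist because each $P_{ij}(\F_p)$ has abelianization $U_i \times U_j$. By \cite{CCKW}, the group $\Gamma_p$ is hyperbolic and acts on a contractible $2$-complex with one triangle as fundamental domain. The stabilizer of that triangle is trivial, the stabilizers of its edges are the $U_i$, and those of its vertices are the $P_{ij}(\F_p)$. So $\Gamma'$ acts freely, and its Betti numbers satisfy
\[
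1-b_1+b_2 = [\Gamma_p:\Gamma'] \Big( 1-\frac{3}{p}+\frac{2}{p^3}+\frac{1}{p^4} \Big) > 1 .
\]
Thus $H^2(\Gamma',\Z)$ has an element of infinite order, and Theorem~\ref{thm_H2} applies. An extension of a hyperbolic group with finite kernel is hyperbolic.
\end{proof}

\begin{corollary}\label{cor_linear}
If $\ell$ is odd, every finite-dimensional representation of $\Gamma$ over a field of characteristic $\ell$ has finite image.
\end{corollary}

\begin{proof}
The image lies in $\mathrm{GL}_n(A)$ for a finitely generated $\F_\ell$-domain $A$. This ring embeds in $\kappa[[u]]$ for some finite field $\kappa$: complete at a smooth closed point, and send a system of local parameters to algebraically independent elements of $u\kappa[[u]]$. The representation then extends continuously to $\wh\Gamma$. We now use de Jong's conjecture \cite{dJ}, proved by Gaitsgory for odd $\ell$ \cite{Gai}. It says that, for a smooth curve $C$ over $\F$, every continuous homomorphism $\pi_1(C) \to \mathrm{GL}_n(\kappa((u)))$ has finite image on the geometric fundamental group. Theorem~\ref{thm_line} finishes the proof.
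\end{proof}

\begin{remark}\label{rmk_limits}
Suppose that a profinite group is a quotient of $\pi_1(V)$ for a smooth geometrically connected variety $V$ over $\F$, and that $\pi_1(\overline V)$ maps onto it. By Lemma~\ref{lem_weights} with $i=1$, none of its open subgroups maps onto $\Z_\ell$. So Theorems~\ref{thm_space} and~\ref{thm_line} have no analogue for the free product of the $U_i$. Some bound on $q$ is also necessary. For $q=2$, $r=3$ and three groups of type $A_2$, the amalgam is the $(4,4,4)$ triangle reflection group, which has a surface group as a subgroup of finite index.
\end{remark}

\end{document}
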